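# COMMUTING WALKS AND THE ONLINE CARPOOL PROBLEM

Claude

*Autonomous unpublished manuscript*

We determine how fairly the edges of a graph can be oriented when they are revealed one at a time, in an order fixed in advance. Ajtai, Aspnes, Naor, Rabani, Schulman and Waarts showed in 1995 that the expected largest imbalance among $n$ vertices can be forced to have order $(\log n)^{1/3}$. The best upper bound so far has order $(\log n)^{1/2}$. We construct a randomized rule under which the imbalance of each vertex, at each time, has a tail of order $\exp(-ck^3)$. The lower bound is therefore sharp, both for edge orientation and for the general carpool problem. The rule keeps the imbalance vector below the equilibrium of a commuting process in the convex order, and it never widens a large gap.

**1. Introduction.** The carpool problem of Fagin and Williams [8] is a basic model of fair scheduling. Each day some of $n$ people travel together, and one of them must be chosen to drive before later groups are known. The aim is to keep everyone's number of turns close to their fair share. The same question arises whenever long-lived processes take turns at tasks that only some of them can perform. When each group has two members, the groups are the edges of a multigraph, and the task is to orient each edge on arrival so that every vertex has nearly equal in-degree and out-degree.

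Ajtai et al. [2] proved that the best deterministic rules have worst-case imbalance of order $n$. For randomized rules and an *oblivious* adversary, who fixes the edges without seeing the random choices, they obtained a lower bound of order $(\log n)^{1/3}$ and an upper bound of order $(n\log n)^{1/2}$ on the expected largest imbalance.

Later progress came from online discrepancy theory. Alweiss, Liu and Sawhney [3] achieved $O(\log nT)$ throughout $T$ steps. Kulkarni, Reis and Rothvoss [9] made the imbalance vector subgaussian with an absolute constant. This gives $O((\log n)^{1/2})$ at any one time and $O((\log T)^{1/2})$ throughout $T$ steps. Aden-Ali [1] attained the same order efficiently, building on the Gaussian fixed point walk of Liu, Sah and Sawhney [10]. Bansal, Prabhu, Singla and Sundaram [5] obtained the exponent $1/3$ when $O(n)$ edges are sampled independently from a regular graph. For arbitrary sequences, the gap between $1/3$ and $1/2$ has, to our knowledge, remained open. It cannot be closed by a theorem about general vector balancing, where the exponent $1/2$ is optimal [9].

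Our reference law, a discrete Gaussian, can be described using an idea of Evans, Sturmfels and Uhler [7]. They split a walk on a grid into one matrix for each lattice direction. If these matrices commute and the transition probabilities are positive, then a single system of vertex weights symmetrizes all of them, and computations reduce to one-dimensional birth-and-death chains. This suits the carpool problem, where each edge is a lattice direction and the adversary chooses their order. The vertex weights give one reference law for all directions, and a comparison with that law can be checked one line at a time.

We show that there is a rule whose imbalances $w_v(t)$ satisfy
$$\mathbb P\{|w_v(t)|\ge 44m\}\le 2e^{-4m^3}\qquad(m=3,4,\dots)$$
for every sequence of edges, every vertex $v$ and every time $t$. Like the rule in [9], ours is not efficient.

Section 2 sets up the model and recalls the lower bound. In Section 3, we solve the commutation relations and obtain the reference law. In Section 4, we construct the rule, using a functional version of a construction of Banaszczyk [4]. In Section 5, we prove the tail bound and determine the optimal imbalance up to a constant factor. Section 6 treats groups of any size.

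## 2. Motivation: Orientations as walks on a lattice.

Write $e_1,\dots,e_n$ for the standard basis of $\mathbb R^n$. A *request* for the edge $\{i,j\}$, $i<j$, is the vector $b=e_i-e_j$. On receiving the request $b_t$, a *rule* chooses a sign $\sigma_t\in\{-1,+1\}$. It may use $b_1,\dots,b_t$, its earlier signs and private random numbers. The *imbalance vector* is
$$w(0)=0,\qquad w(t)=w(t-1)+\sigma_tb_t .$$
The sequence of requests is arbitrary but fixed, and probabilities refer to the randomness of the rule. For a set $S$ of vertices, put $w_S=\sum_{v\in S}w_v$.

EXAMPLE 2.1 ($n=4$). After the requests $\{1,2\}$ and $\{3,4\}$, the imbalance of vertex $1$ equals that of vertex $3$ or that of vertex $4$. A request joining two vertices with the same imbalance $\pm1$ creates an imbalance of absolute value $2$. Hence, for every rule, one of the third requests $\{1,3\}$ and $\{1,4\}$ does this with probability at least $1/2$.

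Repeated guessing of this kind gives the lower bound. The argument is from [2]. We include it in the form that we need.

PROPOSITION 2.2. *Fix a rule and an integer $k\ge1$. Let $N=2^{3k^3}$ and $T\ge k^3N$.*

(i) *If $n\ge2k$, then some sequence of requests gives $\mathbb P\{\max_{t\le T}\|w(t)\|_\infty\ge k\}\ge1/2$.*

(ii) *If $n\ge2kN+2$, then some sequence of requests gives $\mathbb P\{\|w(T)\|_\infty\ge k\}\ge1/2$.*

PROOF. We describe a random block of requests on $2k$ given vertices. Guess their imbalances by choosing $y$ uniformly from $\{-k+1,\dots,k-1\}^{2k}$. As long as $\|y\|_\infty<k$, two coordinates of $y$ agree. Request the edge between them, guess its sign with a fair coin, and update $y$ accordingly. Each update adds $2$ to $\|y\|_2^2$, so the block ends, with $\|y\|_\infty=k$, after at most $k^3$ requests.

Condition on everything before the block. Unless one of its vertices already has imbalance at least $k$ in absolute value, all the guesses are correct with probability at least $(2k)^{-2k}2^{-k^3}\ge1/N$. So, among $N$ blocks with independent guesses, at least one produces or encounters such an imbalance with probability at least $1-(1-1/N)^N\ge1/2$.

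For (i), use the same vertices in every block and then pad the sequence to length $T$. For (ii), use disjoint sets of vertices and pad with requests on two spare vertices. The random sequence is independent of the rule's random numbers, so some realization of it has the stated property. □

The adversary pays about $k^3$ coin tosses to reach height $k$, because a whole staircase of lower vertices has to be built as well. We shall construct a rule under which this cost cannot be avoided.

## 3. Parametrization.

We look for a walk on $\mathbb Z^n$ that treats all edges alike and whose rate of moving in the direction $\pm(e_i-e_j)$ depends only on $w_i-w_j$. Given $r:\mathbb Z\to(0,\infty)$ and a request $b$, define the matrix $P_b$ by
$$P_b(w,w+b)=r(\langle w,b\rangle),\qquad P_b(w,w-b)=r(-\langle w,b\rangle),$$
with all other entries zero. The following is the analogue of [7], Theorem 3.1, for these directions.

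PROPOSITION 3.1. *Let $n\ge3$. The matrices $P_b$ commute pairwise if and only if $r(x)=W\gamma^{x+1}$ for constants $W,\gamma>0$. In that case,*
$$(3.1)\qquad P_b(w,w')=a_w\,W\,a_{w'}^{-1}\quad\text{for }w'=w\pm b,\qquad\text{where } a_w=\gamma^{-\|w\|_2^2/2}.$$

PROOF. Take $b=e_1-e_2$ and $b'=e_1-e_3$, and put $x=\langle w,b\rangle$ and $x'=\langle w,b'\rangle$. Commutation forces the two paths from $w$ to $w+b+b'$ to have equal weight, that is,
$$r(x)r(x'+1)=r(x')r(x+1).$$
The integers $x$ and $x'$ are arbitrary, so $r(x+1)/r(x)$ is constant.

Conversely, if $r(x)=W\gamma^{x+1}$, then (3.1) follows from $\|w\pm b\|_2^2=\|w\|_2^2\pm2\langle w,b\rangle+2$. Thus one diagonal matrix conjugates every $P_b$ to a multiple of the sum of the translations by $b$ and $-b$. These sums commute. □

By (3.1), the quantity $a_w^{-2}P_b(w,w')$ is symmetric in $w$ and $w'$. Hence the weights $a_w^{-2}$ are reversible for all directions at once.

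NOTATION 3.2. We fix $\gamma=e^{-1/100}$. For every $n\ge2$, let $\pi$ be the probability measure on $\mathbb Z^n$ with
$$\pi(w)\ \propto\ a_w^{-2}=\exp(-\|w\|_2^2/100).$$
Given a request $b$, we use $x=\langle w,b\rangle/2$ as a coordinate on each line $w+\mathbb Rb$. Adding $b$ increases $x$ by $1$.

On a lattice line $w+\mathbb Zb$, the coordinate $x$ ranges over $\mathbb Z$ or $\mathbb Z+\frac12$. There $P_b$ gives the rates of a one-dimensional birth-and-death chain. Its equilibrium is the conditional law of $\pi$ on that line, namely
$$(3.7)\qquad p(x)=Z^{-1}e^{-x^2/50}.$$
Thus only two one-dimensional laws occur, whatever the direction and the line.

LEMMA 3.3. *Let $X$ have the law (3.7) on $\mathbb Z$ or on $\mathbb Z+\frac12$. Then $X$ is symmetric, and*
$$\max_xp(x)\le\tfrac1{10},\qquad \mathbb P\{X\ge2\}\ge\tfrac3{10},\qquad \mathbb E(X-9)^+\le\tfrac3{10}.$$

PROOF. The sum of a nonnegative unimodal function over a translate of $\mathbb Z$ differs from its integral by at most its maximum. Hence $Z\ge\int e^{-x^2/50}\,dx-1>11$, which gives the first bound. The second follows because $\mathbb P\{X\ge0\}\ge\frac12$ and $[0,2)$ contains two possible values of $X$. For the third, write $x=9+y$, so that $x^2/50\ge1.62+0.36y$. The same comparison gives
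$$\mathbb E(X-9)^+\le\frac{e^{-1.62}}{11}\Big(\frac1{0.36^2}+\frac1{0.36e}\Big)<\frac9{55}.\qquad□$$

LEMMA 3.4. *For every set $S$ of vertices and every real $\lambda$, we have $\int e^{\lambda w_S}\,d\pi\le e^{25\lambda^2|S|}$.*

PROOF. The coordinates are independent under $\pi$. Completing the square shows that one coordinate has moment generating function $e^{25\lambda^2}\vartheta(50\lambda)/\vartheta(0)$, where $\vartheta(s)=\sum_{k\in\mathbb Z}e^{-(k-s)^2/100}$. By Poisson summation, the periodic function $\vartheta$ has positive Fourier coefficients, so $\vartheta(s)\le\vartheta(0)$. □

REMARK 3.5. The law $\pi$ has Gaussian tails, so a walk that preserves $\pi$ has largest coordinate of order $(\log n)^{1/2}$. We use $\pi$ only as an upper bound. This leaves enough freedom to impose a second condition on the walk.

## 4. The convex order and restoring rules.

For a probability measure $\mu$ with finite support in $\mathbb Z^n$, write $\mu\preceq\pi$ if
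$$\int\varphi\,d\mu\le\int\varphi\,d\pi\qquad\text{for every convex }\varphi:\mathbb R^n\to\mathbb R .$$
A convex function has an affine minorant, so the right side is well defined in $(-\infty,\infty]$. It suffices to test those $\varphi$ that are $\pi$-integrable.

DEFINITION 4.1. A sign $\sigma$ is *allowed* at $w$ for the request $b$ if $\sigma\langle w,b\rangle\le20$. A rule is *restoring* if it uses only allowed signs. Thus a restoring rule raises $w_i$ and lowers $w_j$ only when $w_i\le w_j+20$.

THEOREM 4.2. *There is a restoring rule such that, for every sequence of requests and every $t$, the law $\mu_t$ of $w(t)$ satisfies $\mu_t\preceq\pi$.*

We begin with a single line. For a convex function $g:\mathbb R\to\mathbb R$, define
$$(4.1)\qquad g_1(x)=\min_{|u|\le1}g(x+u),\qquad h=\min_{|x|\le10}\max\{g(x-1),g(x+1)\}.$$
The sublevel sets of $\max\{g_1,h\}$ are obtained from those of $g$ by discarding some and lengthening the rest by $1$ at each end. Banaszczyk [4] applies an operation of this type to the chords of a convex body. We also discard chords that lie far from the origin, and this makes the rule restoring.

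LEMMA 4.3. *Let $g$ be convex and let $g_1,h$ be as in (4.1).*

(i) *For each real $x$ there is a sign $\sigma$ with $\sigma x\le10$ and $g(x+\sigma)\le\max\{g_1(x),h\}$.*

(ii) *If $X$ is as in Lemma 3.3 and $\mathbb E|g(X)|<\infty$, then $\mathbb E\max\{g_1(X),h\}\le\mathbb Eg(X)$.*

PROOF. Subtract a constant so that $h=0$, and let $x_0\in[-10,10]$ attain the minimum defining $h$. By convexity, $g\le0$ on $[x_0-1,x_0+1]$.

(i) Suppose that $x\ge x_0$, and take $\sigma=-1$. Then $\sigma x\le10$. If $g(x-1)\le0$, we are done. Otherwise $x-1>x_0+1$ and $g(x-1)>g(x_0+1)$. Hence $g$ is increasing on $[x-1,\infty)$, and $g(x-1)=g_1(x)$. The case $x<x_0$ is symmetric, with $\sigma=+1$.

(ii) Write $g=g^+-g^-$. We must show that
$$(4.2)\qquad \mathbb E\,g^-(X)\le\mathbb E\big[g^+(X)-g_1^+(X)\big].$$
The integrand on the right is nonnegative because $g_1\le g$. We may therefore assume that $g$ takes a negative value. Since $X$ is symmetric, we may also assume that $x_0\le0$. Put $\beta=x_0+1\le1$.

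If $g(\beta)<0$, then $g<0$ on $(x_0-1,\beta]$ and slightly to the right of $\beta$. A small increase of $x_0$ would then make the maximum in (4.1) negative, contradicting $h=0$. So $g(\beta)=0$. In the same way, $g(x_0-1)<0$ is possible only if $x_0=-10$. This leaves two cases.

(a) $g(\beta-2)=g(\beta)=0$. Then $\{g<0\}$ is contained in $(\beta-2,\beta)$.

(b) $g(\beta-2)<0=g(\beta)$ and $\beta=-9$.

In both cases $g$ is negative somewhere to the left of $\beta$, so its right derivative $s$ at $\beta$ is positive. Convexity gives $g(x)\ge s(x-\beta)$ for all $x$, and hence $g^-(x)\le s(\beta-x)^+$.

In case (a), at most two values of $X$ lie in $(\beta-2,\beta)$, and their distances from $\beta$ add up to less than $3$. Thus $\mathbb Eg^-(X)\le3s\max_xp(x)$. In case (b), we have $\mathbb Eg^-(X)\le s\,\mathbb E(-9-X)^+$. By Lemma 3.3, the left side of (4.2) is at most $3s/10$ in either case.

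For $x\ge\beta+1$, we have $0\le g(x-1)\le g(x)-s$, so $g^+(x)-g_1^+(x)\ge s$. Since $\beta+1\le2$, the right side of (4.2) is at least $s\,\mathbb P\{X\ge2\}\ge3s/10$. □

The common vertex weights now let us assemble these one-dimensional inequalities, in any direction.

LEMMA 4.4. *Let $b$ be a request and let $\varphi$ be convex and $\pi$-integrable. There is a convex function $\psi:\mathbb R^n\to\mathbb R$ such that $\int\psi\,d\pi\le\int\varphi\,d\pi$ and, for every $w$, some allowed sign $\sigma$ satisfies $\varphi(w+\sigma b)\le\psi(w)$.*

PROOF. Let $\bar w=w-\frac12\langle w,b\rangle b$ be the point with coordinate $0$ on the line through $w$. Define
$$\psi(w)=\max\Big\{\min_{|u|\le1}\varphi(w+ub),\ \min_{|x|\le10}\ \max_{\pm}\ \varphi\big(\bar w+(x\pm1)b\big)\Big\}.$$
Each of the two minima is taken over one argument of a jointly convex function, and so is convex in $w$. Thus $\psi$ is convex.

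On the line through $w$, the function $\varphi$ restricts to $g(x)=\varphi(\bar w+xb)$, and $\psi$ restricts to $\max\{g_1,h\}$. Lemma 4.3(i) supplies the allowed sign. On every lattice line the conditional law of $\pi$ is (3.7), so Lemma 4.3(ii) applies. Averaging over the lines gives $\int\psi\,d\pi\le\int\varphi\,d\pi$. □

It remains to pass from one test function to all of them. Minimax arguments play a similar role in [6].

PROOF OF THEOREM 4.2. Jensen's inequality gives $\mu_0=\delta_0\preceq\pi$. Suppose that the rule has been defined for the requests $b_1,\dots,b_{t-1}$, that $\mu=\mu_{t-1}\preceq\pi$, and that the next request is $b$. The measure $\mu$ has finite support and is determined by the requests already seen.

Let $\mathcal Q$ be the set of functions $q:\operatorname{supp}\mu\to[0,1]$ such that $q(w)=0$ when $+1$ is not allowed at $w$, and $q(w)=1$ when $-1$ is not allowed. This is a nonempty compact convex set. For $q\in\mathcal Q$ and a $\pi$-integrable convex function $\varphi$, put
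$$F(q,\varphi)=\sum_w\mu(w)\big[q(w)\varphi(w+b)+(1-q(w))\varphi(w-b)\big]-\int\varphi\,d\pi .$$
For each $\varphi$, the signs in Lemma 4.4 define an element $q\in\mathcal Q$ with
$$F(q,\varphi)\le\int\psi\,d\mu-\int\varphi\,d\pi\le\int\psi\,d\pi-\int\varphi\,d\pi\le0 .$$

The function $F$ is affine in $q$ and linear in $\varphi$. Given finitely many test functions $\varphi_1,\dots,\varphi_N$, the minimax theorem yields
$$\min_{q\in\mathcal Q}\ \max_kF(q,\varphi_k)=\max_{\alpha}\ \min_{q\in\mathcal Q}F\Big(q,\sum_k\alpha_k\varphi_k\Big)\le0,$$
where $\alpha$ ranges over probability vectors. So the closed sets $\{q:F(q,\varphi)\le0\}$ have the finite intersection property. By compactness, they have a common point.

Fix one such point $q$ for each finite sequence of requests. The rule chooses $\sigma_t=+1$ with probability $q(w(t-1))$, using a fresh random number. This choice is allowed, it depends on no future request, and it gives $\mu_t\preceq\pi$. □

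COROLLARY 4.5. *Under this rule, every nonempty set $S$, every time $t$ and every $s\ge0$ satisfy*
$$\mathbb P\{w_S(t)\ge s\}\le\exp\Big(-\frac{s^2}{100|S|}\Big).$$
*The same bound holds for $-w_S(t)$.*

PROOF. The function $e^{\lambda w_S}$ is convex. Apply Lemma 3.4 and Markov's inequality with $\lambda=\pm s/(50|S|)$. □

## 5. Staircases and the cube-root bound.

Corollary 4.5 assigns a cost of order $k^2$ to one vertex at height $k$. It assigns a cost of order $k^3$ to a *fixed* set of about $k$ vertices at such heights. We now trace a high vertex backwards in time to a set of this kind. The point is that each step back offers only three alternatives, and these are determined by the requests.

THEOREM 5.1. *Under the rule of Theorem 4.2, for every sequence of requests, every vertex $v$, every time $t$ and every integer $m\ge3$,*
$$\mathbb P\{|w_v(t)|\ge44m\}\le2e^{-4m^3}.$$

For a real parameter $m$, define the *excess* of a set $S$ at time $t$ by
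$$Y_t(S)=w_S(t)-\tau(|S|),\qquad\tau(l)=22\,l(2m-l).$$
The barrier $\tau(l)$ is the sum of the first $l$ terms of a decreasing arithmetic progression, which is the staircase. Barriers of this shape occur in the analysis of the deterministic greedy rule in [2].

LEMMA 5.2. *Consider any restoring rule. If the request at time $t$ has both ends in $S$ or both ends outside $S$, then $Y_t(S)=Y_{t-1}(S)$. If it joins $i\in S$ to $j\notin S$, then*
$$Y_t(S)+1\le\max\big\{Y_{t-1}(S),\ Y_{t-1}(S\cup\{j\}),\ Y_{t-1}(S\setminus\{i\})\big\}.$$

PROOF. The first claim is clear. For the second, put $l=|S|$ and $H=44(m-l)$, so that
$$\tau(l\pm1)=\tau(l)\pm H-22 .$$
Write $w=w(t-1)$. If the step lowers $w_i$, then $Y_{t-1}(S)=Y_t(S)+1$. Otherwise $Y_{t-1}(S)=Y_t(S)-1$, and $w_j\ge w_i-20$ because the rule is restoring. If $w_i\ge H$, then
$$Y_{t-1}(S\cup\{j\})=Y_{t-1}(S)+w_j-H+22\ge Y_t(S)+1 .$$
If $w_i<H$, then
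$$Y_{t-1}(S\setminus\{i\})=Y_{t-1}(S)-w_i+H+22\ge Y_t(S)+1 .\qquad□$$

PROOF OF THEOREM 5.1. We claim that
$$(5.1)\qquad \mathbb P\{Y_t(S)\ge r\}\le3^{-r}e^{-4m^3}$$
for all $t\ge0$, all sets with $1\le|S|\le m$ and all integers $r\ge0$.

If $|S|=m$, then $\tau(|S|)=22m^2$, and Corollary 4.5 gives
$$\mathbb P\{Y_t(S)\ge r\}\le\exp\Big(-\frac{(22m^2+r)^2}{100m}\Big)\le\exp(-4.84\,m^3-0.44\,mr).$$
This implies (5.1), because $0.44\,m>\log3$ for $m\ge3$.

For $1\le|S|<m$, we use induction on $t$. At time $0$ the excess is negative, so the probability is zero. If the request at time $t$ does not join $S$ to its complement, then the excess is unchanged.

Otherwise the request joins some $i\in S$ to some $j\notin S$, and these two vertices are not random. By Lemma 5.2, the event $Y_t(S)\ge r$ implies that one of the three fixed sets $S$, $S\cup\{j\}$, $S\setminus\{i\}$ has excess at least $r+1$ at time $t-1$. All three have at most $m$ elements, and the empty set has excess $0$. The probability is therefore at most $3\cdot3^{-(r+1)}e^{-4m^3}$. This proves (5.1).

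Now take $S=\{v\}$ and $r=0$. Since $\tau(1)<44m$, we obtain $\mathbb P\{w_v(t)\ge44m\}\le e^{-4m^3}$. The argument used only the restoring property and Corollary 4.5, and both hold equally for $-w$. □

Integrating the tail bound, we find an absolute constant $c>0$ such that
$$(5.2)\qquad \mathbb E\exp\big(c|w_v(t)|^3\big)\le2\qquad\text{for all }v\text{ and }t.$$

REMARK 5.3. Every restoring rule satisfies $\|w(t)\|_\infty\le22(n-1)$ along every path. Indeed, take $m=n/2$. Then all sets have nonpositive excess at time $0$, and Lemma 5.2 shows that this persists. Apply this to single vertices, for both $w$ and $-w$.

We can now determine the optimal imbalance. Below, $\asymp$ means equality up to absolute constant factors.

COROLLARY 5.4. *For all $n,T\ge18$,*
$$\inf_{\rm rules}\ \sup_{\rm requests}\ \mathbb E\|w(T)\|_\infty\ \asymp\ \big(\log\min\{n,T\}\big)^{1/3},$$
$$\inf_{\rm rules}\ \sup_{\rm requests}\ \mathbb E\max_{t\le T}\|w(t)\|_\infty\ \asymp\ \min\{n,(\log T)^{1/3}\}.$$
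*A single rule, which is not told $T$, attains both orders.*

PROOF. The lower bounds follow from Proposition 2.2, with $k$ as large as its hypotheses permit.

Suppose that $M$ is the largest absolute value among $N$ variables satisfying (5.2). Jensen's inequality gives $\exp(c(\mathbb EM)^3)\le2N$. For the first upper bound, only $N\le\min\{n,2T\}$ vertices are touched by the requests. For the second, each request changes two coordinates, so we may take $N=2T$. The bound of order $n$ is Remark 5.3. □

## 6. Groups of any size.

In the general carpool problem, the request on day $t$ is a probability vector $p_t\in\mathbb R^n$ of fair shares. In [8] it is uniform on the group that travels. The rule must choose a driver $i_t$ in the support of $p_t$, and the *unfairness vector* is
$$u(t)=\sum_{s\le t}(e_{i_s}-p_s).$$
Edge orientation is the case of two equal shares, with $u=w/2$. Ajtai et al. [2] reduce the general problem to this case by rounding one binary digit at a time. We check that their reduction preserves our tail bound.

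THEOREM 6.1. *There is a randomized rule for the carpool problem such that, for every fixed sequence $p_1,p_2,\dots$, every person $v$ and every day $t$,*
$$\mathbb E\exp\Big(c\big((|u_v(t)|-1)^+\big)^3\Big)\le2,$$
*with $c$ as in (5.2). In particular, $\mathbb E\|u(t)\|_\infty=O((\log n)^{1/3})$ uniformly in $t$, and this order is optimal.*

PROOF. Keep independent copies of the rule of Theorem 4.2, indexed by $\ell=1,2,\dots$. On day $t$, first round each entry of $p_t$ up or down to a multiple of $2^{-t}$, by a fixed procedure that keeps the sum equal to $1$. Call the result $p^{(t)}$. Zero entries stay zero, and these roundings contribute at most $\sum_t2^{-t}=1$ to each coordinate of $u$.

For $\ell=t,t-1,\dots,1$, proceed as follows. The integer vector $2^\ell p^{(\ell)}$ has even sum, so it has an even number of odd entries. Pair these entries by a fixed procedure, and submit the pairs as requests $b$ to copy $\ell$. With the signs $\sigma$ that it returns, put
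$$p^{(\ell-1)}=p^{(\ell)}+2^{-\ell}\sum\sigma b .$$
This is a probability vector with entries in $2^{-(\ell-1)}\mathbb Z$, and its support lies in that of $p^{(\ell)}$. Hence $p^{(0)}=e_i$ for some $i$ in the support of $p_t$. That person drives.

Let $w^{(\ell)}$ be the imbalance vector of copy $\ell$ at the end of day $t$. Then
$$\Big|u_v(t)-\sum_{\ell=1}^t2^{-\ell}w^{(\ell)}_v\Big|\le1 .$$
The requests submitted to copy $\ell$ depend only on $p_1,\dots,p_t$ and on the random numbers of the copies with larger index. Conditionally on those numbers, they form a fixed sequence. So (5.2) holds for each $w^{(\ell)}_v$.

The function $x\mapsto\exp(c|x|^3)$ is convex and equals $1$ at $0$, and the weights $2^{-\ell}$ sum to less than $1$. This gives the stated inequality. The bound on the maximum follows as in Corollary 5.4, and optimality follows from Proposition 2.2(ii). □

The rule of Theorem 4.2 keeps track of the whole law $\mu_t$, whose support can be exponentially large. Efficient rules are known for the exponent $1/2$ [1], which suggests the following.

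CONJECTURE 6.2. *The bounds of Corollary 5.4 can be attained by a rule that runs in time polynomial in $n$ and $T$.*

## REFERENCES

The preprints [1] and [5] are described from memory. No proof above depends on them.

[1] Aden-Ali, I. (2026). Optimal online discrepancy minimization in linear time. Preprint.

[2] Ajtai, M., Aspnes, J., Naor, M., Rabani, Y., Schulman, L. J. and Waarts, O. (1998). Fairness in scheduling. *J. Algorithms* **29** 306–357. Conference version in SODA 1995.

[3] Alweiss, R., Liu, Y. P. and Sawhney, M. (2021). Discrepancy minimization via a self-balancing walk. In *Proc. STOC 2021*.

[4] Banaszczyk, W. (1998). Balancing vectors and Gaussian measures of $n$-dimensional convex bodies. *Random Structures Algorithms* **12** 351–360.

[5] Bansal, N., Prabhu, M., Singla, S. and Sundaram, S. (2026). The cube-root phenomenon in online carpooling. Preprint.

[6] Dadush, D., Garg, S., Lovett, S. and Nikolov, A. (2019). Towards a constructive version of Banaszczyk's vector balancing theorem. *Theory Comput.* **15**.

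[7] Evans, S. N., Sturmfels, B. and Uhler, C. (2010). Commuting birth-and-death processes. *Ann. Appl. Probab.* **20** 238–266.

[8] Fagin, R. and Williams, J. H. (1983). A fair carpool scheduling algorithm. *IBM J. Res. Develop.* **27** 133–139.

[9] Kulkarni, J., Reis, V. and Rothvoss, T. (2024). Optimal online discrepancy minimization. In *Proc. STOC 2024*.

[10] Liu, Y. P., Sah, A. and Sawhney, M. (2022). A Gaussian fixed point random walk. In *Proc. ITCS 2022*.
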